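\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Abf}{\mathbf A}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Cbf}{\mathbf C}
\newcommand{\Dbf}{\mathbf D}
\newcommand{\Ebf}{\mathbf E}
\newcommand{\pbf}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\title[Unique tangent cones outside codimension three]{Area-minimizing currents have unique tangent cones outside a set of codimension three}
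\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that an $m$-dimensional area-minimizing integral current in a Riemannian manifold has a unique tangent cone at $\Hcal^{m-2}$-a.e.\ point, and that its flat singular points of degree $1$ are $\Hcal^{m-2}$-null. Both exceptional sets turn out to have Hausdorff dimension at most $m-3$. Together with the theorem of De Lellis and Skorobogatova on flat points of higher degree, this gives the $(m-2)$-rectifiability of the singular set. The excess decay theorems of the earlier proofs are replaced by one inequality for mass ratios, which is proved away from the spine by induction on the multiplicity.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider an $m$-dimensional integral current $T$ which minimizes area in an open subset of a Riemannian manifold $\Sigma$ of dimension $m+\bar n$. The points of that open set which lie in $\spt(T)\setminus\spt(\partial T)$ are called \emph{interior}. We write $\Sing(T)$ for the interior points near which $T$ is not an integer multiple of an embedded submanifold. Almgren \cite{Alm} showed that $\Sing(T)$ has Hausdorff dimension at most $m-2$. Our purpose is to give a short proof of the following refinement, due to De Lellis, Minter and Skorobogatova \cite{DMS}.

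\begin{theorem}\label{t:main}
Suppose that $\bar n\geq2$ and that $\Sigma$ is complete and of class $C^{3,\kappa_0}$ for some $\kappa_0>0$. Then the set $\Sing(T)$ is $(m-2)$-rectifiable, and the singular points with more than one tangent cone form an $\Hcal^{m-2}$-null set.
\end{theorem}

The case $m=2$ is contained in \cite{Wh1,Cha,DSS}, so we take $m\geq3$, as does \cite{DMS}. A singular point is \emph{flat} if one of its tangent cones is a multiple of a plane. De Lellis and Skorobogatova \cite{DSk1} attach to each flat singular point $q$ a \emph{singularity degree} $\mathrm I(T,q)\in[1,\infty)$, and they prove the following in \cite{DSk2}.

\begin{theorem}\label{t:DSk}
The flat singular points with $\mathrm I(T,q)>1$ form an $(m-2)$-rectifiable set.
\end{theorem}

The work \cite{DMS} takes this as an input and proves the two remaining facts: the flat points of degree $1$ are $\Hcal^{m-2}$-null, and the tangent cone is unique at $\Hcal^{m-2}$-a.e.\ singular point which is not flat. We prove both in a stronger form. Here $T_{q,r}$ is the image of $T$ under $p\mapsto(p-q)/r$.

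\begin{theorem}\label{t:new}
Let $T$ and $\Sigma$ be as in Theorem \ref{t:main}. There is a set $Z$ of Hausdorff dimension at most $m-3$ with the following properties.
\begin{itemize}
\item[(i)] At every interior point $q\notin Z$ there is a unique tangent cone $C_q$. Moreover there is $\mu=\mu(q)>0$ such that $T_{q,r}(\omega)=C_q(\omega)+O(r^\mu)$ for each smooth $m$-form $\omega$ supported in the closed unit ball.
\item[(ii)] Every flat singular point $q\notin Z$ has $\mathrm I(T,q)>1$.
\item[(iii)] The singular points outside $Z$ which are not flat lie in countably many $(m-2)$-dimensional Lipschitz graphs.
\end{itemize}
\end{theorem}

Theorem \ref{t:main} follows at once from Theorems \ref{t:DSk} and \ref{t:new}. The papers \cite{DSk1,DSk2} enter only through Theorem \ref{t:DSk} and Proposition \ref{p:coarse}, both of which are also inputs of \cite{DMS}. Parts (i) and (iii), and hence the whole uniqueness statement, use neither of them.

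The quantity whose decay we prove is the difference $W(q,r)$ between the mass ratio at scale $r$ and the density. Take $m-1$ points of the same integer density, in general position at scale $r$, and let $V$ be the $(m-2)$-plane through them. The increments of their mass ratios control how far $T$ is from being a cone invariant along $V$. Our main inequality, Theorem \ref{t:pinch}, says that they also control $W$ itself, linearly. It rests on three observations.
\begin{itemize}
\item By the first variation formula, $W$ can be computed in an annular region at a definite distance from $V$.
\item In that region the desired inequality is additive: it holds for $T$ if it holds for each of finitely many disjoint pieces of $T$.
\item If the inequality failed, a blow-up would split $T$ in that region into pieces of smaller multiplicity. So we can argue by induction.
\end{itemize}
A covering argument then gives the power decay of $W$ outside a set of dimension $m-3$.

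\subsection{Comparison with earlier works}
Besides \cite{DMS} there is an independent proof of Theorem \ref{t:main}, in Euclidean space, by Krummel and Wickramasekera \cite{KW1,KW2,KW3,KW4}. Both \cite{DMS} and \cite{KW2} prove that the distance from $T$ to a union of planes decays, provided the points of high density leave no gaps along the spine. Following Simon \cite{Si2} and Wickramasekera \cite{Wi}, they approximate $T$ by graphs over a possibly degenerate cone, prove estimates up to the spine, and analyze a linearized problem there. In \cite{DMS} this also requires pruning and balancing the cone, a Whitney decomposition, and separate collapsed and non-collapsed blow-ups. None of these steps appears below, and no result of \cite{DMS} or \cite{KW1,KW2,KW3,KW4} is used. On the other hand, we do not recover their excess decay theorems, nor the locally uniform estimates and local finiteness of measure in \cite{KW2}. To our knowledge the bound $m-3$ is new.

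Several ideas are borrowed. The closest ancestor of Theorem \ref{t:pinch} is in Simon's work \cite{Si3} on multiplicity one surfaces, where the \L ojasiewicz inequality bounds an area excess by a power of the deviation from conical and cylindrical symmetry. For $m=2$ our inequality corresponds to the one White \cite{Wh1} derives from his epiperimetric inequality. The vector fields of Section \ref{s:variation} are of the kind used in \cite{Si2}, and induction on the multiplicity through separation of sheets is central in \cite{Wi}. Proposition \ref{p:blowup}(c) is a qualitative substitute for the height bounds of \cite{DMS,KW2} and, like them, rests on the H\"older estimate for Dir-minimizers. The use of pinched points in general position and the dichotomy of Section \ref{s:decay} come from Naber and Valtorta \cite{NV}, and the counting of scales from Cheeger and Naber \cite{CN}.

\section{Preliminaries and notation}

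\subsection{Notation}
As in \cite{DMS}, we regard $\Sigma$ as a submanifold of $\R^{m+n}$. Balls of $\R^{m+n}$ are denoted by $\Bbf_r(q)$ and balls of $\R^m$ by $B_r(\xi)$. The volume of the unit ball of $\R^k$ is $\omega_k$. The orthogonal projections onto a subspace $\alpha$ and its complement are $\pbf_\alpha$ and $\pbf_\alpha^\perp$. For a vector $v$, we write $v^\perp$ for its component normal to the approximate tangent plane of the current under consideration. The density is $\Theta(T,q)$.

All currents will satisfy the following assumption, in which $c_0$ is a small dimensional constant.

\begin{assumption}\label{a:main}
Up to a rigid motion, $\Sigma$ is the graph of an entire $C^2$ map $\Psi:\R^{m+\bar n}\to\R^{n-\bar n}$ with $|D\Psi|\leq c_0$. The number $\Abf\in(0,c_0]$ is an upper bound for its second fundamental form. $T$ is an $m$-dimensional integer rectifiable current with bounded support which minimizes area in $\Sigma$.
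\end{assumption}

The assumption is preserved by restriction to Borel sets, and by passing to $T_{q,r}$ with $r\leq1$, which replaces $\Abf$ by $r\Abf$. For sequences $T_k$ the corresponding bounds are called $\Abf_k$. Theorem \ref{t:new} is local. After restricting to a small ball, rescaling, and modifying $\Sigma$ far away, we may thus suppose that the current in it satisfies Assumption \ref{a:main} and $\partial T\res\Bbf_3=0$, and consider only points $q\in\Bbf_1$.

When we work over the plane $\pi_0=\R^m\times\{0\}$ we write $p=(\xi,z)\in\R^m\times\R^n$ and $\Cbf_r(\xi)=B_r(\xi)\times\R^n$. We say that $T$ is \emph{$Q$-sheeted} in $\Cbf_r(\xi)$ if it has no boundary there and $(\pbf_{\pi_0})_\sharp(T\res\Cbf_r(\xi))=Q\llbracket B_r(\xi)\rrbracket$. In that case we set, for Borel sets $B\subset B_r(\xi)$,
\[
\mathbf e_T(B):=\|T\|(B\times\R^n)-Q|B|=\frac12\int_{B\times\R^n}|\vec T-\vec\pi_0|^2\,d\|T\|,\qquad
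\Ebf(T,\Cbf_r(\xi)):=\frac{\mathbf e_T(B_r(\xi))}{\omega_mr^m}.
\]
In a ball, $\Ebf(T,\Bbf_r(q))$ is the minimum over oriented planes $\pi$ of $(2\omega_mr^m)^{-1}\int_{\Bbf_r(q)}|\vec T-\vec\pi|^2\,d\|T\|$. For $Q$-valued maps we follow \cite{DS1}: they take values in $\mathcal A_Q(\R^n)$, whose metric is $\mathcal G$.

\subsection{Known results}
We use freely the basic theory in \cite{Si1}: the constancy theorem, the monotonicity formula with the resulting mass bounds, the upper semicontinuity of the density, and compactness, which includes the local convergence of mass measures and of supports. We also need the following classical facts.
\begin{itemize}
\item[(A1)] $\big|\int\dv_TX\,d\|T\|\big|\leq m\Abf\int|X|\,d\|T\|$ for $C^1$ vector fields $X$ with compact support disjoint from $\spt(\partial T)$.
\item[(A2)] Let $U$ be bounded and open, $\partial T\res U=0$, $K\subset U$ compact, and $\alpha$ an $m$-dimensional subspace. Then
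\[
\sup_{\spt(T)\cap K}\dist^2(\cdot,\alpha)\leq C\int_U\dist^2(\cdot,\alpha)\,d\|T\|+C\Abf,
\]
where $C$ depends on $K$, $U$ and a bound for $\|T\|(U)$. This is the mean value inequality of \cite{All,MS} for the convex function $\dist^2(\cdot,\alpha)$.
\item[(A3)] A nonzero area-minimizing cone which is invariant along an $(m-2)$-dimensional subspace $V$ equals $\sum_jQ_j\llbracket\alpha_j\rrbracket$, where the $Q_j$ are positive integers and the $\alpha_j\supset V$ are oriented $m$-planes with $\alpha_i\cap\alpha_j=V$ for $i\neq j$ (see \cite{Mor,Wh1}). In particular, the \emph{spine} $\{v:\Theta(C,v)\geq\Theta(C,0)\}$ of a non-flat area-minimizing cone $C$, which is the subspace of its translation invariances, has dimension at most $m-2$.
\item[(A4)] The interior points of non-integer density form a set of dimension at most $m-3$. This follows from (A3) and Almgren's stratification \cite{Alm,Wh2}.
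\end{itemize}
From the linear theory we need \cite[Theorem 3.9, Propositions 3.10 and 3.20, Theorem 0.11]{DS1}.
\begin{itemize}
\item[(D1)] There is $\gamma=\gamma(m,Q)\in(0,1)$ such that every Dir-minimizer $w$ on $B_R$ is continuous and satisfies $\int_{B_\rho}|Dw|^2\leq C(\rho/R)^{m-2+2\gamma}\int_{B_R}|Dw|^2$ for $\rho\leq R$.
\item[(D2)] A sequence of Dir-minimizers bounded in $W^{1,2}(B_1)$ has a subsequence converging in $L^2$ to a locally Dir-minimizing map, and the energies converge on smaller balls.
\item[(D3)] Outside a closed singular set of dimension at most $m-2$, a Dir-minimizer is locally a sum of smooth harmonic sheets, any two of which are identical or disjoint.
\end{itemize}
The link between the two theories is Almgren's approximation theorem, in the version of De Lellis and Spadaro \cite{DS2}. We can afford errors which are linear in $\Abf$, and this allows a simple formulation.

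\begin{theorem}\label{t:approx}
For all $Q$ and $\eta\in(0,1)$ there is $\eps>0$ with the following property. Let $T$ be $Q$-sheeted in $\Cbf_{4r}(\xi)$, with $r\leq1$. Suppose that $\bar E:=\Ebf(T,\Cbf_{4r}(\xi))+r\Abf\leq\eps$ and that $|z|\leq\eps r$ on $\spt(T)\cap\Cbf_{4r}(\xi)$. Then there are a closed set $K\subset B_r(\xi)$ and maps $f,w:B_r(\xi)\to\mathcal A_Q(\R^n)$, with $w$ Dir-minimizing, such that
\begin{itemize}
\item[(i)] $\operatorname{Lip}(f)\leq\eta$, $T$ coincides with the graph of $f$ over $K$, and $|B_r(\xi)\setminus K|\leq\eta r^m$;
\item[(ii)] $\big|\mathbf e_T(B_\rho(\xi))-\frac12\int_{B_\rho(\xi)}|Df|^2\big|\leq\eta\bar Er^m$ for all $\rho\leq r$;
\item[(iii)] $\int_{B_r(\xi)}\big(r^{-2}\mathcal G(f,w)^2+(|Df|-|Dw|)^2\big)\leq\eta\bar Er^m$.
\end{itemize}
\end{theorem}

Let us explain how this is read off from \cite{DS2}, with $r=1$. The excess being small, $\pi_0$ is close to a tangent plane of $\Sigma$, so $\Sigma$ is a graph of small slope over a plane containing $\pi_0$, as required there. Parts (i) and (ii) are \cite[Theorem 2.4]{DS2}. With the Poincar\'e inequality they give
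\begin{equation}\label{e:f-bound}
\|f\|_{W^{1,2}}\leq C\sup_{\spt(T)\cap\Cbf_4(\xi)}|z|+C\bar E^{1/2}.
\end{equation}
If the excess $E$ is at most $c\eta\Abf$ for a small constant $c$, then (iii) holds with a constant $w$, again by the Poincar\'e inequality. Otherwise $\Abf\leq E^{1/2}$ for small $\eps$. Then \cite[Theorem 2.6]{DS2} gives (iii), with any prescribed constant in place of $\eta$, for a map $(u,\Psi(\cdot,u))$ with $u$ Dir-minimizing. The coordinates are those of \cite[Remark 2.5]{DS2}, in which $|D\Psi|\leq C\bar E^{1/2}$ and $|D^2\Psi|\leq C\bar E$. If $\ell$ is the linearization of $\Psi(\cdot,0)$ at $\xi$, then $w:=(u,\ell)$ is Dir-minimizing. It differs from $(u,\Psi(\cdot,u))$ in $W^{1,2}$ by at most $C\bar E^{1/2}\|u\|_{W^{1,2}}+C\bar E\leq C(\eps\bar E)^{1/2}$.

Finally, here is the only property of the singularity degree that we use. It is contained in \cite[Section 3.1 and Corollary 4.3]{DSk1}, where the limit $\bar f$ is called a coarse blow-up and $R\geq1$ is a fixed constant.

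\begin{proposition}\label{p:coarse}
Let $q$ be a flat singular point with $\mathrm I(T,q)=1$, and let $r_k\downarrow0$ be such that $E_k:=\Ebf(T,\Bbf_{Rr_k}(q))\to0$. Let $\pi_k$ be a plane attaining $E_k$, and let $f_k$ be the Lipschitz approximation of $T_{q,r_k}$ over the unit disk of $\pi_k$ given by \cite[Theorem 2.4]{DS2}. Then $r_k^2=o(E_k)$. Up to rotations and a subsequence, $E_k^{-1/2}f_k$ converges in $L^2_{\rm loc}$ to a $1$-homogeneous map $\bar f$ with positive energy and zero average.
\end{proposition}

In this situation \cite[Theorem 2.4]{DS2} also shows that the current agrees with the graph of $f_k$ outside a set of measure $o(1)$, on which the energy of $f_k$ is $o(E_k)$.

\subsection{Main inequality}
Let $T$ be the current of Theorem \ref{t:new}, localized as above. In this subsection, in Section \ref{s:pinch} and in Part \ref{part:3}, constants may depend on $T$.

Fix a smooth $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi'<0$ on $[0,1)$, $\varphi=0$ on $[1,\infty)$ and $\int_{\R^m}\varphi(|\xi|^2)\,d\xi=1$. For $q\in\Bbf_1$ and $r\leq1$ let
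\[
\theta(q,r):=r^{-m}\int\varphi\big(|p-q|^2/r^2\big)\,d\|T\|(p),\qquad W(q,r):=\theta(q,r)-\Theta(T,q)+C_0\Abf r .
\]
Test (A1) with $X=\varphi(|p-q|^2/r^2)(p-q)$ and use $\|T\|(\Bbf_r(q))\leq Cr^m$. For a sufficiently large $C_0$, which we now fix, we get
\[
\partial_rW(q,r)\geq\Abf+2r^{-m-3}\int\big|\varphi'\big(|p-q|^2/r^2\big)\big|\,|(p-q)^\perp|^2\,d\|T\|(p).
\]
Hence $W(q,\cdot)$ is increasing, tends to $0$ as $r\downarrow0$, and is at least $\Abf r$. Integrating over $[2r,3r]$ gives
\begin{equation}\label{e:mono}
r\Abf+r^{-m-2}\int_{\Bbf_r(q)}|(p-q)^\perp|^2\,d\|T\|(p)\leq C\big[W(q,3r)-W(q,2r)\big]\qquad\text{for }r\leq\tfrac13 .
\end{equation}
For a positive integer $Q$ we set $S_Q:=\{q\in\Bbf_1:\Theta(T,q)=Q\}$.

\begin{theorem}[Pinching inequality]\label{t:pinch}
For every $Q$ and $\tau\in(0,1)$ there are $\eps_*\in(0,1)$ and $C_*\geq1$ with the following property. Let $r\leq\frac1{12}$ and $q_0,\dots,q_{m-2}\in S_Q$. Suppose that
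\begin{itemize}
\item[(i)] for $i\geq1$, $|q_i-q_0|\leq r$ and $q_i$ is at distance at least $\tau r$ from the affine hull of $q_0,\dots,q_{i-1}$;
\item[(ii)] $W(q_i,12r)\leq\eps_*$ for all $i$.
\end{itemize}
Then
\begin{equation}\label{e:pinch}
W(q_0,r)\leq C_*\sum_{i=0}^{m-2}\big[W(q_i,12r)-W(q_i,r)\big].
\end{equation}
\end{theorem}

\subsection{Structure of the paper}
Part \ref{part:1} shows that the supports converge in a blow-up over a single plane. Part \ref{part:2} uses this to prove Theorem \ref{t:pinch}, with the induction on the multiplicity carried out in Proposition \ref{p:sheet}. Part \ref{part:3} deduces Theorem \ref{t:new}.

\part{Convergence of Supports in the Blow-up}\label{part:1}

\section{Main statement}
Conclusions (a) and (b) below are standard. Conclusion (c) is what will allow us to cut a current into pieces.

\begin{proposition}\label{p:blowup}
Let $T_k$ be $Q$-sheeted in $\Cbf_4$, and let $N_k\to0$ be positive numbers with
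\[
\Ebf(T_k,\Cbf_4)+\Abf_k+\sup_{\spt(T_k)\cap\Cbf_4}|z|^2=O(N_k).
\]
Then there is a locally Dir-minimizing $u=\sum_i\llbracket u_i\rrbracket:B_1\to\mathcal A_Q(\R^n)$ such that, along a subsequence:
\begin{itemize}
\item[(a)] $\int G(\xi,N_k^{-1/2}z)\,d\|T_k\|\to\int\sum_iG(\xi,u_i(\xi))\,d\xi$ for every $G\in C_c(B_1\times\R^n)$;
\item[(b)] $N_k^{-1}\mathbf e_{T_k}(B_\rho)\to\frac12\int_{B_\rho}|Du|^2$ for every $\rho<1$;
\item[(c)] if $(\xi_k,z_k)\in\spt(T_k)$ and, along a further subsequence, $(\xi_k,N_k^{-1/2}z_k)\to(\bar\xi,\bar z)\in B_1\times\R^n$, then $\bar z$ is one of the values of $u(\bar\xi)$.
\end{itemize}
\end{proposition}

\section{Proof of Proposition \ref{p:blowup}}

\subsection{A Morrey estimate}
We first transfer (D1) to currents.

\begin{lemma}\label{l:morrey}
There are $\vartheta\in(0,\frac14)$ and $\eps_1>0$, depending only on $Q,m,n$, with the following property. Let $T$ be $Q$-sheeted in $\Cbf_r(\xi)$, with $r\leq1$, and set $F(\rho):=\Ebf(T,\Cbf_\rho(\xi))+\rho\Abf$. If $F(r)\leq\eps_1$ and $|z|\leq\eps_1r$ on $\spt(T)\cap\Cbf_r(\xi)$, then $F(\vartheta r)\leq\vartheta^{\gamma-2}F(r)$.
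\end{lemma}

\begin{proof}
Apply Theorem \ref{t:approx} with radius $r/4$. By (ii) and (iii), the energy of $w$ is at most $CF(r)r^m$, and
\[
\mathbf e_T(B_{\vartheta r}(\xi))\leq\int_{B_{\vartheta r}(\xi)}|Dw|^2+2\eta F(r)r^m .
\]
Thus (D1) gives $F(\vartheta r)\leq(C\vartheta^{2\gamma-2}+C\eta\vartheta^{-m}+\vartheta)F(r)$. Choose first $\vartheta$, then $\eta$, and then $\eps_1$.
\end{proof}

\subsection{Proof of (a) and (b)}
Apply Theorem \ref{t:approx} to $T_k$ with $\eta=\eta_k\to0$, obtaining $K_k$, $f_k$ and $w_k$. By \eqref{e:f-bound} and (iii), the maps $N_k^{-1/2}w_k$ are bounded in $W^{1,2}$. Let $u$ be their limit given by (D2). By (iii), $N_k^{-1/2}f_k$ also converges to $u$ in $L^2$, with convergence of the energies on smaller balls. So (b) follows from (ii). Conclusion (a) follows from (i), since the mass of $T_k$ over $B_1\setminus K_k$ is at most $Q|B_1\setminus K_k|+\mathbf e_{T_k}(B_1)\to0$.

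\subsection{Proof of (c)}
Suppose that (c) fails. Since $u$ is continuous, there is $\sigma>0$ such that $B_{2\sigma}(\bar\xi)\subset B_1$ and all values of $u$ on this ball are at distance more than $3\sigma$ from $\bar z$. Put $r_k:=\sigma N_k^{1/2}$. We claim that, for large $k$,
\begin{equation}\label{e:morrey}
\Ebf(T_k,\Cbf_r(\xi_k))\leq CN_kr^{\gamma-2}\qquad\text{for }r_k\leq r\leq1,
\end{equation}
where from now on $C$ may depend on $\sigma$. Indeed, fix $\Lambda\geq\sigma$ so large that $|z|\leq\eps_1\Lambda N_k^{1/2}$ on the supports. For $r\geq\Lambda N_k^{1/2}$ the height hypothesis of Lemma \ref{l:morrey} holds, and $N_kr^{\gamma-2}\leq CN_k^{\gamma/2}\to0$. Hence, starting from $F(1)=O(N_k)$, we can apply the lemma successively at all radii $\vartheta^j\geq\Lambda N_k^{1/2}$. Every $r\in[r_k,1]$ is comparable to, and no larger than, one of these radii, so \eqref{e:morrey} follows.

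Take a smooth $\zeta:\R^n\to[0,1]$ which equals $1$ within distance $2\sigma$ of $\bar z$ and vanishes at distance $3\sigma$ or more. With $d\xi$ the volume form of $\pi_0$, let
\[
\zeta_k(z):=\zeta(N_k^{-1/2}z),\qquad\varphi_r(\xi):=r^{-m}\varphi\big(|\xi-\xi_k|^2/r^2\big),\qquad J_k(r):=T_k(\zeta_k\varphi_r\,d\xi).
\]
We estimate $J_k'$ as in the modified Jerrard--Soner estimate of \cite{DS2}. We have $r\,\partial_r\varphi_r\,d\xi=-d\Xi_r$, where $\Xi_r$ is the contraction of $\varphi_r\,d\xi$ with the vector $\xi-\xi_k$. Since $T_k$ has no boundary in $\Cbf_4$, we get $rJ_k'(r)=T_k(d\zeta_k\wedge\Xi_r)$. The form $d\zeta_k\wedge\Xi_r$ vanishes on $\vec\pi_0$, and its norm is at most $CN_k^{-1/2}r^{1-m}$. By the Cauchy--Schwarz inequality and \eqref{e:morrey},
\begin{equation}\label{e:J}
|J_k'(r)|\leq CN_k^{-1/2}r^{-m}\int_{\Cbf_r(\xi_k)}|\vec T_k-\vec\pi_0|\,d\|T_k\|\leq Cr^{\gamma/2-1}\qquad\text{for }r_k\leq r\leq1 .
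\end{equation}

For large $k$, on the ball of radius $r_k/2$ centered at $(\xi_k,z_k)$ we have $\zeta_k=1$ and $\varphi_{r_k}\geq\varphi(\frac14)r_k^{-m}$. The lower mass bound at a point of the support gives $\int\zeta_k\varphi_{r_k}\,d\|T_k\|\geq c>0$. Therefore
\[
J_k(r_k)\geq c-C\,\Ebf(T_k,\Cbf_{r_k}(\xi_k))=c-o(1).
\]
On the other hand, for each fixed $\rho<\sigma$, (a) and the choice of $\sigma$ give $J_k(\rho)\to0$. Integrating \eqref{e:J} from $r_k$ to $\rho$ we obtain $c\leq C\rho^{\gamma/2}$, which is false for small $\rho$. \qed

\part{Proof of the Pinching Inequality}\label{part:2}

Throughout this part $V=\R^{m-2}\times\{0\}$, with basis $e_1,\dots,e_{m-2}$, and $p=(y,x)\in V\times V^\perp$. We use the map
\[
\Phi(p):=(y,|x|^2),
\]
and write $(y,s)$ for the points of its target $\R^{m-2}\times[0,\infty)$. For every $m$-plane $\alpha\supset V$, the map $\Phi$ pushes $\Hcal^m\res\alpha$ forward to $\omega_2\,dy\,ds$. The failure of $T$ to be a cone invariant along $V$ is measured by
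\[
\delta^2:=|x^\perp|^2+\sum_{j}|e_j^\perp|^2,\qquad\Dbf(T,U):=\Abf+\int_U\delta^2\,d\|T\| .
\]

\section{First variation estimates}\label{s:variation}

\begin{lemma}\label{l:variation}
Let $\Omega\subset\R^{m-2}\times[0,\infty)$ be bounded and relatively open, and let $U=\Phi^{-1}(\Omega)$. Let $a:\overline\Omega\to\R$ and $b:\overline\Omega\to\R^{m-2}$ be $C^1$ and vanish on the relative boundary of $\Omega$, and set $\psi:=(b,2sa)$. Let $g\in C^1(U)$ satisfy $|g|\leq1$, be independent of $y$, and be $0$-homogeneous in $x$. If $\partial T\res U=0$, then
\begin{equation}\label{e:variation}
\Big|\int_Ug\,(\dv\psi)\circ\Phi\,d\|T\|\Big|\leq C\,\Dbf(T,U)+C\int_U|\nabla g|\,\delta\,d\|T\|,
\end{equation}
where $C$ depends only on $\Omega,a,b$ and a bound for $\|T\|(U)$.
\end{lemma}

\begin{proof}
Let $X:=b\circ\Phi+(a\circ\Phi)\,x$. For a $C^1$ function $h(y,s)$, the gradient of $h\circ\Phi$ is a bounded linear combination of $x$ and the $e_j$, and so is $X$. Their normal components are therefore $O(\delta)$. Moreover $\dv_Tx=2+\sum_j|e_j^\perp|^2$. Using $v^\top\cdot v'=v\cdot v'-v^\perp\cdot v'^\perp$, we find
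\[
\dv_TX=(\dv_yb+2a+2s\,\partial_sa)\circ\Phi+O(\delta^2)=(\dv\psi)\circ\Phi+O(\delta^2).
\]
Since $\nabla g\cdot X=0$, it follows that $\dv_T(gX)=g\,(\dv\psi)\circ\Phi+O(\delta^2+|\nabla g|\delta)$. Now apply (A1) to $gX$. This is allowed because $|X|\leq C\dist(\cdot,\partial U)$, so cutting off in a thin layer along $\partial U$ costs at most a constant times the mass of that layer.
\end{proof}

If $\overline\Omega\subset\{s>0\}$, the lemma applies to every $C^1$ field $\psi$ vanishing on $\partial\Omega$. We record two consequences. For an $m$-plane $\beta\supset V$ let
\[
g_\beta(p):=\dist^2(p,\beta)/|x|^2 .
\]

\begin{corollary}\label{c:variation}
Let $\Omega$ be a ball with $\overline\Omega\subset\{s>0\}$, and let $\Omega'$ be the concentric ball whose radius is smaller by the factor $\sqrt{m/(m+1)}$. Set $U=\Phi^{-1}(\Omega)$ and $U'=\Phi^{-1}(\Omega')$, and suppose that $\partial T\res U=0$. Then:
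\begin{itemize}
\item[(i)] $\big|\int\chi\circ\Phi\,d\|T\|\big|\leq C_\chi\Dbf(T,U)$ for every $\chi\in C_c^\infty(\Omega)$ with $\int\chi=0$;
\item[(ii)] $\int_Ug_\beta\,d\|T\|\leq C\int_{U'}g_\beta\,d\|T\|+C\,\Dbf(T,U)$ for every $m$-plane $\beta\supset V$.
\end{itemize}
The constants depend also on $\Omega$ and on a bound for $\|T\|(U)$, but not on $\beta$.
\end{corollary}

\begin{proof}
For (i), write $\chi=\dv\psi$ with $\psi\in C_c^\infty(\Omega;\R^{m-1})$ and take $g=1$. For (ii), let $\rho$ be the radius of $\Omega$ and $t\in\R^{m-1}$ the position relative to its center. Take $g=g_\beta$ and $\psi=(\rho^2-|t|^2)\,t$. Then $\dv\psi=(m-1)\rho^2-(m+1)|t|^2$ is bounded, and is at most $-\rho^2$ outside $\Omega'$. Since $|\nabla g_\beta|\leq Cg_\beta^{1/2}$ on $U$, the last term of \eqref{e:variation} is absorbed by Young's inequality.
\end{proof}

\section{The inequality away from the spine}

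The next proposition is the core of the proof. It concerns currents close to a single plane, and they need only be defined in an annular region.

\begin{proposition}\label{p:sheet}
Let $\Omega$ and $U$ be as in Corollary \ref{c:variation}, let $\alpha\supset V$ be an oriented $m$-plane, and let $Q\geq1$. Let $T_k=T_k\res U$ be currents of bounded mass, without boundary in $U$, such that
\[
\Abf_k\to0,\qquad T_k\to Q\llbracket\alpha\rrbracket\ \text{ in }U,\qquad\sup_{\spt(T_k)}\dist(\cdot,\alpha)\to0 .
\]
Then, for every $\chi\in C_c^\infty(\Omega)$,
\begin{equation}\label{e:sheet}
M_k(\chi):=\int\chi\circ\Phi\,d\|T_k\|-Q\,\omega_2\int\chi=O\big(\Dbf(T_k,U)\big).
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $Q$, assuming the statement for all smaller multiplicities and all balls. Write $D_k:=\Dbf(T_k,U)$. Fix $\chi_0\in C_c^\infty(\Omega)$ with $\int\chi_0=1$ and put $M_k:=M_k(\chi_0)$. The mass measures converge, so $M_k\to0$. By Corollary \ref{c:variation}(i),
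\begin{equation}\label{e:transfer}
M_k(\chi)=M_k\int\chi+O(D_k)\qquad\text{for every }\chi\in C_c^\infty(\Omega).
\end{equation}
If \eqref{e:sheet} fails, we may thus pass to a subsequence along which $D_k=o(|M_k|)$.

Let $\alpha_k$ minimize $\int_Ug_\beta\,d\|T_k\|$ among the $m$-planes $\beta\supset V$, and let $H_k$ be the minimum. Then $H_k\to0$ and $\alpha_k\to\alpha$. Rotations which fix $V$ preserve $\Phi$ and $\delta$. Applying such rotations, converging to the identity, we may assume that $\alpha_k=\alpha$. Set
\[
N_k:=H_k+|M_k|,\qquad\text{so that}\qquad N_k\to0\quad\text{and}\quad D_k=o(N_k).
\]
We write $\xi=\pbf_\alpha(p)$ and $z=\pbf_\alpha^\perp(p)$.

\medskip
\noindent\textbf{Step 1: blow-up.}
By (A2), $|z|^2=O(N_k)$ on $\spt(T_k)$, locally uniformly in $U$. By the constancy theorem, $(\pbf_\alpha)_\sharp T_k$ equals $Q\llbracket\alpha\rrbracket$ on any given compact subset of $\alpha\cap U$ once $k$ is large. Let $\mathrm{vol}_\alpha$ be the constant $m$-form dual to $\vec\alpha$, and let $\chi\in C_c^\infty(\Omega)$. Then $T_k\big((\chi\circ\Phi\circ\pbf_\alpha)\,\mathrm{vol}_\alpha\big)=Q\omega_2\int\chi$. Also $|\chi\circ\Phi-\chi\circ\Phi\circ\pbf_\alpha|\leq C|z|^2\leq Cg_\alpha$ on $U$, because $|x|^2=|\pbf_\alpha(x)|^2+|z|^2$. Hence, using \eqref{e:transfer},
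\begin{equation}\label{e:excess}
\begin{aligned}
\frac12\int\chi\circ\Phi\;|\vec T_k-\vec\alpha|^2\,d\|T_k\|&=\int\chi\circ\Phi\,d\|T_k\|-T_k\big((\chi\circ\Phi)\,\mathrm{vol}_\alpha\big)\\
&=M_k\int\chi+O(H_k)+o(N_k).
\end{aligned}
\end{equation}
In particular the excess of $T_k$ is $O(N_k)$ over every disk compactly contained in $\alpha\cap U$. After a fixed rescaling, Proposition \ref{p:blowup} applies over each such disk. We cover $\alpha\cap U$ by countably many of the resulting smaller disks and take a diagonal subsequence. By (a) the limits agree on overlaps. They define a continuous, locally Dir-minimizing map $u:\alpha\cap U\to\mathcal A_Q(\alpha^\perp)$, for which (a), (b) and (c) hold locally.

\medskip
\noindent\textbf{Step 2: the limit is a sum of disjoint linear maps.}
Let $S^1$ be the unit circle of $\alpha\cap V^\perp$. For $(y,s)\in\Omega$ and $e\in S^1$ put $v(y,s,e):=s^{-1/2}u(y,s^{1/2}e)$. Given a smooth, compactly supported $G$ on $(\alpha\cap V^\perp)\times\alpha^\perp$ with $|G|\leq1$, and given $\psi\in C_c^\infty(\Omega;\R^{m-1})$, apply Lemma \ref{l:variation} with
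\[
g(p)=G\Big(\frac{\pbf_\alpha(x)}{|x|},\frac{z}{N_k^{1/2}|x|}\Big).
\]
Since $|\nabla g|\leq CN_k^{-1/2}$, the right-hand side of \eqref{e:variation} is at most $CD_k+C(D_k/N_k)^{1/2}\to0$. Passing to the limit on the left by (a), we obtain
\[
\int_\Omega\dv\psi(y,s)\int_{S^1}\sum_iG\big(e,v_i(y,s,e)\big)\,de\,dy\,ds=0 .
\]
So the inner integral does not depend on $(y,s)$. As $G$ is arbitrary and $v$ is continuous, $v$ does not depend on $(y,s)$. In other words, $u$ is independent of $y$ and $1$-homogeneous.

The singular set of $u$ is then a union of sets $\{(y,s^{1/2}e):(y,s)\in\Omega\}$, each of dimension $m-1$. By (D3) it is empty. Hence $u$ is locally a sum of harmonic sheets which are identical or disjoint, and by continuity each sheet inherits the invariances of $u$. A harmonic function which is $1$-homogeneous and depends on two variables solves $h''+h=0$ on the circle, so it is linear. Since $\alpha\cap U$ is connected, we conclude that
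\[
u=\sum_{j=1}^JQ_j\llbracket L_j\rrbracket .
\]
Here the $Q_j$ are positive integers with sum $Q$, the $L_j:\alpha\to\alpha^\perp$ are linear and vanish on $V$, and $L_i\neq L_j$ at every point of $\alpha\cap U$ when $i\neq j$. With $U'$ as in Corollary \ref{c:variation}, conclusion (c) and the bound $|z|=O(N_k^{1/2})$ give
\begin{equation}\label{e:close}
\sup_{\spt(T_k)\cap U'}\ \min_j\big|z-N_k^{1/2}L_j(\xi)\big|=o(N_k^{1/2}).
\end{equation}

\medskip
\noindent\textbf{Step 3: the case $J\geq2$.}
Choose $c>0$ such that $|L_i-L_j|\geq3c$ near $\alpha\cap\overline{U'}$ for $i\neq j$, and set
\[
T_k^j:=T_k\res\big\{p\in U':|z-N_k^{1/2}L_j(\xi)|<cN_k^{1/2}\big\}.
\]
By \eqref{e:close}, for large $k$ these currents have disjoint supports and no boundary in $U'$, and they add up to $T_k\res U'$. By (a), $\|T_k^j\|\to Q_j\Hcal^m\res\alpha$ in $U'$. By \eqref{e:excess}, it follows that $T_k^j\to Q_j\llbracket\alpha\rrbracket$ in $U'$. Since $Q_j<Q$, the inductive hypothesis applies to each sequence $T_k^j$ with the ball $\Omega'$, and $\Dbf(T_k^j,U')\leq D_k$. Summing over $j$ gives $M_k(\chi)=O(D_k)$ for every $\chi\in C_c^\infty(\Omega')$. By \eqref{e:transfer}, $M_k=O(D_k)$, a contradiction.

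\medskip
\noindent\textbf{Step 4: the case $J=1$.}
This is the only case when $Q=1$, and it does not use the inductive hypothesis. The graph $\beta_k$ of $N_k^{1/2}L_1$ is an $m$-plane containing $V$. By \eqref{e:close}, $g_{\beta_k}=o(N_k)$ uniformly on $\spt(T_k)\cap U'$. The minimality of $H_k$ and Corollary \ref{c:variation}(ii) give
\[
H_k\leq\int_Ug_{\beta_k}\,d\|T_k\|\leq C\int_{U'}g_{\beta_k}\,d\|T_k\|+CD_k=o(N_k).
\]
By (a), this forces $u=Q\llbracket0\rrbracket$. By (b), the left-hand side of \eqref{e:excess} is then $o(N_k)$, and so $M_k=o(N_k)$. Thus $N_k=H_k+|M_k|=o(N_k)$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{t:pinch}}\label{s:pinch}

Suppose that the theorem fails for some $Q$ and $\tau$. Then for each $k$ there are $r_k$ and $q_0^k,\dots,q_{m-2}^k$ which satisfy the hypotheses with $\eps_*=1/k$, and for which
\begin{equation}\label{e:contra}
W(q_0^k,r_k)>kP_k,\qquad\text{where }P_k:=\sum_i\big[W(q_i^k,12r_k)-W(q_i^k,r_k)\big].
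\end{equation}
Note that $P_k\to0$, and that $r_k\to0$ because $W(q,r)\geq\Abf r$. Let $T_k:=T_{q_0^k,r_k}$ and $v_i:=(q_i^k-q_0^k)/r_k$. After a rotation, we may assume that $v_1,\dots,v_{m-2}$ span $V$.

\subsection{The limit cone}
By hypothesis (i), each $e_j$ is a linear combination of the $v_i$ with coefficients bounded in terms of $\tau$ and $m$. Since $v_i=p-(p-v_i)$ and $x=p-y$, we get $\delta^2\leq C\sum_{i=0}^{m-2}|(p-v_i)^\perp|^2$ on $\Bbf_3$. As $\Bbf_3\subset\Bbf_4(v_i)$, inequality \eqref{e:mono} at radius $4r_k$ yields
\begin{equation}\label{e:DP}
\Dbf(T_k,\Bbf_3)\leq CP_k .
\end{equation}
A subsequence of $T_k$ converges to a current $T_\infty$ without boundary. It minimizes area in a linear subspace, hence in $\R^{m+n}$. By \eqref{e:DP}, both $p\wedge\vec T_k$ and $e_j\wedge\vec T_k$ tend to $0$ in $L^1(\|T_k\|\res\Bbf_3)$. Therefore $p\wedge\vec T_\infty=e_j\wedge\vec T_\infty=0$ in $\Bbf_3$. By the homotopy formula, $T_\infty$ agrees in $\Bbf_3$ with a cone invariant along $V$. So (A3) gives
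\[
T_\infty\res\Bbf_3=\sum_jQ_j\llbracket\alpha_j\rrbracket\res\Bbf_3,\qquad\sum_jQ_j=\lim_k\theta(q_0^k,r_k)=Q .
\]

\subsection{Moving away from the spine}
Let $\chi(y,s):=\varphi(|y|^2+s)$, so that $\int\chi\circ\Phi\,d\|T_k\|=\theta(q_0^k,r_k)$ and $\omega_2\int\chi=1$. Take a smooth function $\zeta(s)$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The field
\[
\psi:=\Big(0,\ \zeta(s)\int_0^s\chi(y,t)\,dt\Big)
\]
has the form required in Lemma \ref{l:variation}, with $U=\Bbf_3$. Its divergence is $\chi-\tilde\chi$, where $\tilde\chi:=-\zeta'(s)\int_0^\infty\chi(y,t)\,dt$. The function $\tilde\chi$ has the same integral as $\chi$ and is supported in $\{|y|\leq1,\ 1\leq s\leq2\}$. The lemma with $g=1$ and \eqref{e:DP} give
\begin{equation}\label{e:away}
\theta(q_0^k,r_k)=\int\tilde\chi\circ\Phi\,d\|T_k\|+O(P_k).
\end{equation}

\subsection{Conclusion}
Let $\Omega\subset\R^{m-1}$ be the ball of radius $\frac54$ centered at $(0,\frac32)$, and let $U=\Phi^{-1}(\Omega)$. Then $\tilde\chi\in C_c^\infty(\Omega)$ and $\overline U\subset\Bbf_3\setminus V$. The planes $\alpha_j$ are disjoint in $\overline U$, and the supports of the $T_k$ converge. So for large $k$ we can write $T_k\res U=\sum_jT_k^j$, where $T_k^j$ is the part of $T_k\res U$ near $\alpha_j$. Each sequence $T_k^j$ satisfies the hypotheses of Proposition \ref{p:sheet}, with $\alpha_j$ and $Q_j$. Summing over $j$ and using \eqref{e:DP} and \eqref{e:away}, we obtain $\theta(q_0^k,r_k)=Q+O(P_k)$. Since also $r_k\Abf=O(P_k)$, we have $W(q_0^k,r_k)=O(P_k)$. This contradicts \eqref{e:contra}. \qed

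\part{Decay, Uniqueness and Rectifiability}\label{part:3}

\section{Decay of the mass ratio}\label{s:decay}

We say that $q\in\Bbf_1$ is \emph{good} if it belongs to some $S_Q$ and $W(q,r)=O(r^{2\mu})$ as $r\downarrow0$, for some $\mu=\mu(q)>0$. Let $Z$ be the set of points of $\spt(T)\cap\Bbf_1$ which are not good.

\begin{proposition}\label{p:dimension}
$Z$ has Hausdorff dimension at most $m-3$.
\end{proposition}

\begin{proof}
By (A4), it suffices to show that $\Hcal^{m-3+3\sigma}(Z\cap S_Q)=0$ for every $Q$ and every $\sigma>0$.

There is $C_1=C_1(m,n)\geq1$ such that, for $\tau<1$, every set of diameter at most $r$ can be partitioned into at most $C_1\tau^{-(m+n)}$ sets of diameter at most $\tau r$. If the set lies within distance $\tau r$ of an affine $(m-3)$-plane, then $C_1\tau^{-(m-3)}$ sets suffice. Fix $\tau\leq\frac1{12}$ with $2C_1\leq\tau^{-\sigma}$. Let $\eps_*$ and $C_*$ be given by Theorem \ref{t:pinch}, and put $\lambda:=1/(mC_*)$.

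\medskip
\noindent\textbf{Step 1: a dichotomy.}
Let $F\subset S_Q$ be nonempty with diameter at most $r\leq\frac1{12}$, and suppose that $M:=\sup_FW(\cdot,12r)\leq\eps_*$. Set
\[
F^-:=\{q\in F:W(q,r)\leq(1-\lambda)M\},\qquad F^+:=F\setminus F^- .
\]
We claim that $F^+$ lies within distance $\tau r$ of an affine $(m-3)$-plane. Otherwise we could choose successively $q_0,\dots,q_{m-2}\in F^+$ satisfying the hypotheses of Theorem \ref{t:pinch}. Each term of the sum in \eqref{e:pinch} is then at most $\lambda M$, so
\[
(1-\lambda)M<W(q_0,r)\leq C_*(m-1)\lambda M=\big(1-\tfrac1m\big)M\leq(1-\lambda)M,
\]
which is impossible. We partition $F^+$ into at most $C_1\tau^{-(m-3)}$ sets and $F^-$ into at most $C_1\tau^{-(m+n)}$ sets, all of diameter at most $\tau r$. We call them the \emph{positive} and \emph{negative} children of $F$. Since $12\tau r\leq r$, the supremum of $W(\cdot,12\tau r)$ is at most $M$ on every child, and at most $(1-\lambda)M$ on a negative one.

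\medskip
\noindent\textbf{Step 2: iteration.}
Since $W(q,r)\to0$ for each $q$, the set $S_Q$ is a countable union of sets $F_0$ to which Step 1 applies, each with some radius $r_0$. Fix one of them and iterate Step 1. The sets of generation $k$ partition $F_0$ and have diameter at most $\tau^kr_0$. Call such a set \emph{slow} if at most $\nu k$ of the $k$ steps leading to it are negative, where $\nu:=\sigma/(m+n)$. There are $2^k$ sequences of signs, so the number of slow sets of generation $k$ is at most
\[
2^kC_1^k\,\tau^{-(m-3)k}\,\tau^{-(m+n)\nu k}\leq\tau^{-(m-3+2\sigma)k}.
\]
The sum of their diameters raised to the power $m-3+3\sigma$ is at most $\tau^{\sigma k}$, which is summable in $k$. Hence the points lying in slow sets of infinitely many generations form an $\Hcal^{m-3+3\sigma}$-null set. Every other $q\in F_0$ satisfies $W(q,\tau^kr_0)\leq(1-\lambda)^{\nu k}$ for all large $k$. By the monotonicity of $W$, such a point is good.
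\end{proof}

\section{Proof of Theorem \ref{t:new}}

It remains to check (i), (ii) and (iii) at good points.

\subsection{Uniqueness of tangent cones}
Let $q$ be good, and let $\omega$ be a smooth $m$-form supported in $\overline\Bbf_1$. Denote by $i_p$ the contraction with the position vector. Cartan's formula and the absence of boundary give, for small $r$,
\[
r\frac d{dr}T_{q,r}(\omega)=-T_{q,r}(i_p\,d\omega)=-\int\langle d\omega,p\wedge\vec T_{q,r}\rangle\,d\|T_{q,r}\| .
\]
Since $|p\wedge\vec T_{q,r}|=|p^\perp|$, the Cauchy--Schwarz inequality and \eqref{e:mono} bound the right-hand side by $C_\omega W(q,3r)^{1/2}=O(r^\mu)$. Hence $T_{q,r}(\omega)$ converges as $r\downarrow0$, with error $O(r^\mu)$. All tangent cones at $q$ therefore agree in $\Bbf_1$, and so they coincide. This proves (i).

\subsection{Flat points}
Let $q$ be a good flat singular point, so that $C_q=Q\llbracket\pi\rrbracket$ for some plane $\pi$. Apply (i) to $\omega=\varphi(|p|^2)\,\mathrm{vol}_\pi$, for which $C_q(\omega)=Q$. We get
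\[
\frac12\int\varphi(|p|^2)\,|\vec T_{q,r}-\vec\pi|^2\,d\|T_{q,r}\|=\theta(q,r)-T_{q,r}(\omega)=O(r^\mu).
\]
Thus $E(r):=\Ebf(T,\Bbf_r(q))=O(r^\mu)$. Also $E(r)>0$, because $q$ is singular. Choose $\rho_k\leq1/k$ at which $\rho^{-\mu}E(\rho)$ is at least half of its supremum over $(0,1/k]$. Then
\begin{equation}\label{e:top}
E(t\rho_k)\leq2t^\mu E(\rho_k)\qquad\text{for all }t\leq1 .
\end{equation}

Suppose that $\mathrm I(T,q)=1$, and apply Proposition \ref{p:coarse} with $Rr_k=\rho_k$, so that $E_k=E(\rho_k)$. Fix $t<\frac14$. The excess of $T_{q,r_k}$ in $\Bbf_{2t}$ relative to $\pi_k$ is $O(E_k)$. So the optimal plane in this ball is the graph over $\pi_k$ of a linear map $L_k=O(E_k^{1/2})$. By \eqref{e:top} and the remark after Proposition \ref{p:coarse},
\[
\int_{B_t}\sum_i|Df_{k,i}-L_k|^2\leq Ct^{m+\mu}E_k+o(E_k),
\]
with $C$ independent of $t$. Divide by $E_k$ and use the lower semicontinuity of the energy. We find a linear map $L$ with $\int_{B_t}\sum_i|D\bar f_i-L|^2\leq Ct^{m+\mu}$. Since $\bar f$ has zero average, the left-hand side is at least $\int_{B_t}|D\bar f|^2$. By homogeneity the latter equals $ct^m$, with $c>0$ independent of $t$. This is a contradiction for small $t$, and (ii) follows.

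\subsection{Rectifiability}
Fix $Q$, and let $q\in S_Q$ be a good point at which $C_q$ is not flat. Suppose that $q_j\in S_Q\setminus\{q\}$, $q_j\to q$ and $(q_j-q)/|q_j-q|\to v$. By (i) and the upper semicontinuity of the density, $\Theta(C_q,v)\geq Q$. So $v$ lies in the spine of $C_q$, which has dimension at most $m-2$ by (A3). Hence there are an integer $l$ and an $(m-2)$-plane $V$, taken from a fixed countable dense family, such that
\[
|\pbf_V^\perp(q'-q)|\leq|\pbf_V(q'-q)|\qquad\text{for all }q'\in S_Q\cap\Bbf_{1/l}(q).
\]
The points $q$ which share the same $Q$, $V$ and $l$, and which lie in a given ball of diameter less than $1/l$, are contained in a Lipschitz graph over $V$. This proves (iii), and completes the proofs of Theorems \ref{t:new} and \ref{t:main}. \qed

\end{document}
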